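\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathbb O}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title[Coverings ramified along the discriminant]{On the coverings of the moduli space of hypersurfaces ramified along the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite coverings of the moduli space of hypersurfaces of degree $d$ in $\PP^m$, $m\geq 2$. It is proved that, for $d$ large with respect to $m$, a covering ramified along every divisor over the discriminant is of general type. In particular, every non-trivial Galois \'etale covering of the moduli stack of smooth hypersurfaces is of general type. So is the moduli space of plane curves of large degree with numbered inflection points.
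\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Several enumerative problems of the 19th century admit a rational parametrization of the problem together with all its solutions. The pencil of O.~Hesse \cite{He} parametrizes, up to projective equivalence, the plane cubics with their nine inflection points. Seven points of the plane give a quartic with its $28$ bitangents, and six points give a cubic surface with its $27$ lines. The monodromy groups of these problems, and of their analogues in higher degrees, were computed by J.~Harris \cite{Ha}. The birational geometry of the variety of inflection points of cubics was studied by Vik.~S.~Kulikov \cite{Ku2}, who proved that its irregularity vanishes, and by V.~L.~Popov \cite{Po}, who proved that it is rational. It is natural to ask what becomes of these varieties when the degree grows. We show that for large degree the local monodromy at one nodal hypersurface can force general type.

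Fix $m\geq 2$ and put $n=m+1$. Let $V$ be the space of complex forms of degree $d$ in $x_0,\dots,x_m$. Let $\Delta(f)=\Res(\partial_0f,\dots,\partial_mf)$ be the discriminant, and $\mathcal B\subset\PP(V)$ the hypersurface $\Delta=0$. By a {\it covering} we mean a finite surjective $PGL_n$-equivariant morphism $\varphi:X\to\PP(V)$, where $X$ is normal and irreducible. We write $X/PGL_n$ for a smooth projective model of the field $\CC(X)^{PGL_n}$.

\begin{thm}\label{main}
For every $m\geq2$ there is a number $d_0(m)$ with the following property. If $d\geq d_0(m)$ and a covering $\varphi:X\to\PP(V)$ is ramified along every irreducible component of $\varphi^{-1}(\mathcal B)$, then $X/PGL_n$ is of general type.
\end{thm}

Nothing is assumed about the degree of $\varphi$, its monodromy group, or its other branch divisors. In the following corollaries $d\geq d_0(m)$.

\begin{cor}\label{c1}
Every connected finite Galois \'etale covering of degree $>1$ of the moduli stack $[(\PP(V)\setminus\mathcal B)/PGL_n]$ is of general type. In particular, for every $\ell\geq2$, each component of the moduli space of smooth hypersurfaces with a basis of the middle cohomology modulo $\ell$ is of general type.
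\end{cor}

\begin{cor}\label{c2}
The moduli space of plane curves of degree $d$ with numbered inflection points is of general type. This remains true if at most five of the points are left unnumbered. The moduli space of plane curves with numbered bitangents is also of general type.
\end{cor}

\begin{cor}\label{c3}
Let $\varphi$ be a Galois covering with group $G$, and let $\tau\in G$ be the monodromy of a small loop around $\mathcal B$. Let $B\subset\PP(V)$ be an irreducible curve of geometric genus $\leq1$ which passes through a very general point and does not lie in the closure of an orbit. Then the monodromy group of $\varphi$ over $B$ contains a conjugate of $\tau$.
\end{cor}

For odd $d$ the theorem applies already to the double covering defined by $\sqrt\Delta$. Hence the Bombieri--Lang conjecture would imply that, over a fixed number field, the forms with square discriminant are not Zariski dense in $V$.

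The closest earlier results concern sufficiently high level. For locally symmetric varieties, general type at high level is due to Y.-S.~Tai and D.~Mumford (see \cite{Mu2}). It was proved for families of abelian varieties by D.~Abramovich and A.~V\'arilly-Alvarado \cite{AV}, and for variations of Hodge structure by Y.~Brunebarbe \cite{Br} and Y.~Deng \cite{De}. These arguments use high ramification along the boundary. In Theorem \ref{main}, ramification of index two over one divisor suffices, although the base is unirational.

The classical examples above show that some restriction on $d$ is needed. We do not compute $d_0(m)$, and the exact list of exceptional degrees remains open. The theorem fails for $m=1$, since $M_{0,d}$ is rational. The word ``every'' cannot be replaced by ``some'', since the variety of plane curves with one marked inflection point is birational to a projective bundle over the flag variety.

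In \S1 we collect facts on multiplicities and slopes. In \S2 we estimate the poles of the invariant volume form along an arbitrary divisor of $X/PGL_n$ (Propositions \ref{deep}--\ref{integral}). Here we adapt Teissier's criterion of integral dependence \cite{Te}, Mumford's inequality for Chow forms \cite{Mu1}, and the idea of the Reid--Tai criterion \cite{Ta}. The estimate loses a term of relative order $1/d$. In \S3 this term is recovered from the Yukawa coupling of the cyclic coverings $z^d=f(x)$, which E.~Viehweg and K.~Zuo \cite{VZ} used in the study of rigidity. The theorem and its corollaries are proved in \S4.

Throughout, $m$ is fixed and $d$ is large. The positive constants $c,C$ and those in $O(\cdot)$ depend only on $m$. The symbol $o(1)$ refers to $d\to\infty$ and is uniform in all other data. We put $N=\dim V\sim d^m/m!$ and $D=N-n^2$.

\section{Multiplicities and slopes}

\subsection{On the multiplicities of ideals.}
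Let $k$ be an algebraically closed field of characteristic zero, $R=k[[t]]$, and $v$ the valuation with $v(t)=1$. Let $\mathfrak a$ be an ideal sheaf on $\PP^r_R$ which contains a power of $t$ and is generated by forms of degree $\delta$. Let $\overline{\mathfrak a}$ be its integral closure. On the normalized blow-up of $\mathfrak a$, let $Z$ be the Cartier divisor defined by $\mathfrak a$ and $H$ the hyperplane class. Put
$$e(\mathfrak a,\delta)=Z\cdot\sum_{i=0}^r(\delta H)^i(\delta H-Z)^{r-i},\qquad
\bar e(\mathfrak a,\delta)=\frac{e(\mathfrak a,\delta)}{(r+1)\delta^r}.$$
If $\mathfrak a$ has finite colength, then $e(\mathfrak a,\delta)$ is its Hilbert--Samuel multiplicity. The next claim is standard (compare \cite[\S2]{Mu1}).

\begin{claim}\label{mult}
$(i)$ The colength of $H^0(\mathfrak a^l(l\delta))$ in $R[x]_{l\delta}$, divided by the rank of $R[x]_{l\delta}$, equals $l\,\bar e(\mathfrak a,\delta)$ plus a term bounded in $l$.

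$(ii)$ For forms $g_0,\dots,g_r\in H^0(\overline{\mathfrak a}(\delta))$ we have $v(\Res(g_0,\dots,g_r))\geq e(\mathfrak a,\delta)$. Equality holds for general linear combinations of any forms of degree $\delta$ generating $\mathfrak a$.

$(iii)$ Let $\mathfrak a$ be generated by monomials $t^{\rho(\alpha)}x^\alpha$, $|\alpha|=\delta$. Then $e(\mathfrak a,\delta)=(r+1)!\int\bar\rho$, where $\bar\rho$ is the greatest convex minorant of $\rho$ on the simplex of exponents.
\end{claim}

For $(ii)$, recall that $v(\Res)$ is the intersection number of the divisors of the $g_i$, and each of them is $Z$ plus a member of the free system $|\delta H-Z|$.

Let $\Pi\subset\PP^r_R$ be a hyperplane with general reduction. The binomial formula writes $e(\mathfrak a,\delta+1)$ as a sum of the multiplicities of general linear sections, with coefficient $\binom{r+1}{j}$ in codimension $j$. Hence
\begin{equation}\label{binom}
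e(\mathfrak a,\delta+1)\geq e(\mathfrak a,\delta)+(r+1)\,e(\mathfrak a|_\Pi,\delta).
\end{equation}

\begin{lem}\label{chow}
If a lattice $\Lambda\subset R[x]_\delta$ of colength $A$ lies in $H^0(\overline{\mathfrak a}(\delta))$, then $A\geq\operatorname{rk}\Lambda\cdot\bar e(\mathfrak a,\delta)$.
\end{lem}

\begin{proof}
This is Mumford's argument. The resultant has total degree $(r+1)\delta^r$ and is the Chow form of the Veronese variety. By Kempf's theorem on homogeneous varieties \cite{Ke}, it is semistable under $SL(k[x]_\delta)$. Let $I$ be an invariant of degree $q>0$ with $I(\Res)\neq0$. Let $u$ be a linear map taking $R[x]_\delta$ onto $\Lambda$. By Claim \ref{mult}$(ii)$, the coefficients of $\Res\circ u$ are divisible by $t^{e(\mathfrak a,\delta)}$. It remains to take valuations in the identity
$$I(\Res\circ u)=(\det u)^{q(r+1)\delta^r/\operatorname{rk}\Lambda}I(\Res).\qedhere$$
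\end{proof}

We write $\mathcal J(\cdot)$ for multiplier ideals. The next lemma is an algebraic relative of Aubin's improved Moser--Trudinger inequality \cite{Au}. Its proof uses degeneration to monomial ideals, as in \cite{FEM}.

\begin{lem}\label{vertex}
Let $r\geq1$ and $\kappa=(r+2)/\delta$. Let $p_0,\dots,p_r\in\PP^r(R)$ have linearly independent reductions. If $p_i^*\mathcal J(\mathfrak a^\kappa)\subset(t^j)$ for some integer $j\geq1$ and all $i$, then $\bar e(\mathfrak a,\delta)\geq j/\kappa$.
\end{lem}

\begin{proof}
Take the $p_i$ as coordinate points and put $M=l\delta$. A general one-parameter subgroup of the diagonal torus degenerates $H^0(\mathfrak a^l(M))$ to a lattice $\bigoplus Rt^{\rho(\alpha)}x^\alpha$ of the same colength. Let $\mathfrak b$ be the ideal generated by this lattice.

The torus fixes the $p_i$. So the multiplier ideal of the total family, with exponent $\kappa/l$, restricts into $(t^j)$ on $p_i\times\mathbb G_m$, and hence on $p_i\times\mathbb A^1$. By the restriction theorem \cite[\S9.5]{La}, we get $p_i^*\mathcal J(\mathfrak b^{\kappa/l})\subset(t^j)$.

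By Howald's theorem \cite[\S9.3]{La}, the vector $(j,1,\dots,1)$ is then not interior to $\kappa/l$ times the Newton polyhedron of $\mathfrak b$ in the $i$-th chart. Since $\mathfrak b$ contains a power of $t$, there is a vector $u^i\in\mathbb R^{r+1}_{\geq0}$ with zero $i$-th coordinate such that
\begin{equation}\label{how}
\frac\kappa l\bigl(\rho(\alpha)+\langle u^i,\alpha\rangle\bigr)\geq j+\sum_pu^i_p\qquad\text{for all }|\alpha|=M.
\end{equation}

Choose $\alpha$ uniformly at random. Let $i$ be the index of its largest coordinate, with ties broken at random. The mean of $\sum\alpha_p^2$ is $M+2M(M-1)/(r+2)$. Since $M\alpha_i\geq\sum\alpha_p^2$, the mean of $\alpha_i$ is at least $2M/(r+2)$. By symmetry, given $i$, each other coordinate has mean at most $M/(r+2)=l/\kappa$. Averaging (\ref{how}), we find that the mean of $\rho$ is at least $lj/\kappa$. Now apply Claim \ref{mult}$(i)$.
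\end{proof}

\subsection{On slopes with respect to movable classes.}
Let $Y$ be a smooth projective variety and $\gamma$ a class in the closed cone of movable curves. This cone is dual to the pseudo-effective cone \cite{BDPP}. The degree of a torsion-free sheaf is $c_1\cdot\gamma$. We use the following facts (see \cite{GKP}). Harder--Narasimhan filtrations exist, and the minimal slope $\mu_{\min}$ is additive in tensor products. By Galois descent, the condition $\mu_{\min}\geq0$ is preserved when a bundle and $\gamma$ are pulled back by a generically finite morphism.

\begin{lem}\label{gamma}
If $Y$ is not of general type, then $\mu_{\min}(T_Y)\geq0$ for some movable class $\gamma\neq0$.
\end{lem}

\begin{proof}
If $Y$ is uniruled, take the class of a free rational curve. Otherwise $K_Y$ is pseudo-effective \cite{BDPP} and not big, so $K_Y\cdot\gamma=0$ for some movable $\gamma\neq0$. By the theorem of Campana and P\u aun \cite{CP}, every torsion-free quotient of $\Omega^1_Y$ then has pseudo-effective determinant. So $T_Y$ is semistable of degree zero.
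\end{proof}

\section{Local invariants of divisors}

\subsection{Models of the generic hypersurface.}\label{models}
Let $\varphi$ be a covering and $Y=X/PGL_n$. A general hypersurface has no non-trivial projective automorphisms. Therefore $\PP(V)$ is generically a $PGL_n$-torsor over its quotient, $X$ is generically the pull-back of this torsor to $Y$, and $\dim Y=D$.

Fix a prime divisor $E\subset Y$ and local coordinates $t,y_2,\dots,y_D$ at a general point of $E=\{t=0\}$. They give an embedding $\CC(Y)\subset k((t))$, where $k=\overline{\CC(E)}$. Let $\KK=\bigcup_qk((t^{1/q}))$, and let $\OO$ be its valuation ring. Lengths of modules over $\OO$ are measured by $v$. In particular, when \S1.1 is applied over $k[[t^{1/q}]]$, lengths and multiplicities are divided by $q$. The vector fields $\xi_1=t\partial_t$ and $\xi_l=\partial/\partial y_l$, $l\geq2$, form a basis of $T_Y(-\log E)$ and act on $\KK$.

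A {\it model} at $E$ is a form $f\in V\otimes\OO$ with non-zero reduction $f_0$ whose moduli point is the image of the generic point of $Y$. Models over $R=k[[t]]$ exist, because the Brauer group of $k((t))$ vanishes. Any two models differ by an element of $GL_n(\KK)$.

For a model $f$, let $\Lambda\subset V\otimes\OO$ be the lattice generated by the $N$ forms $\xi_lf$ and $x_i\partial_jf$. Let $J$ be the ideal sheaf $(\partial_0f,\dots,\partial_mf)$ on $\PP^m_\OO$. Put
$$A=\operatorname{colength}\Lambda,\qquad e=v(\Delta(f)),\qquad h=\frac{e}{n(d-1)^m}=\bar e(J,d-1).$$

A {\it vertical valuation} $w$ is the order of vanishing along a reduced component of the special fibre of a normal birational model of $\PP^m$ over some $k[[t^{1/q}]]$. We normalize $w(t)=1$ and extend $w$ to $\KK(\PP^m)$. Every component of such a special fibre becomes reduced after a base change and normalization.

We evaluate $w$ on forms in an affine chart meeting its centre, say $x_0=1$. Let $\lambda(w)\geq0$ be the order of the relative differential $dx_1\wedge\dots\wedge dx_m$ along $w$. Put
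$$s=\max_w\Bigl(w(f)-\frac dn\lambda(w)\Bigr)\geq0.$$
Thus $-ns/d$ is the least order of the multivalued form $\Omega/f^{n/d}$, where
$$\Omega=\sum(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_m.$$
Since $n/d<1$, the maximum is attained on a semistable log resolution of $f=0$. We call the valuations attaining it {\it extremal}.

Replace $f$ by another model $f\circ g$. Then $h$ and $s$ both increase by $\frac dnv(\det g)$, and the extremal valuations correspond under $g$. Also $\xi_l(f\circ g)\equiv(\xi_lf)\circ g$ modulo the $\KK$-span of the forms $x_i\partial_j(f\circ g)$. Hence $A$ increases by $v(\det g|_V)=\frac{Nd}{n}v(\det g)$. So the numbers
$$a(E)=A-Nh,\qquad b(E)=\frac Nd(h-s)$$
do not depend on the model.

\begin{claim}\label{teis}
For every vertical valuation $w$ and every $g\in\Lambda$,
$$w(g)\geq w(J)\geq w(f)-\lambda(w),\qquad w(f)\leq d\lambda(w).$$
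In particular, $\Lambda\subset H^0(\overline J(d))$.
\end{claim}

\begin{proof}
The local ring of $w$ is essentially smooth over $k[[t^{1/q}]]$. So $\xi_l$ extends to a derivation $\xi_l+\sum c_i\partial_i$ of this ring, with $w(c_i)\geq0$. This derivation preserves the maximal ideal, and therefore does not decrease $w$. Since $f\in J$, we get $w(\xi_lf)\geq w(J)$.

For any polynomial $G$, the order of $dG\wedge dx_2\wedge\dots\wedge dx_m$ is at least $w(G)$. Hence $w(\partial_1G)\geq w(G)-\lambda(w)$, and likewise for the other affine variables. With Euler's formula this gives the second inequality. The third follows because some derivative of $f$ of order $\leq d$ reduces to a non-zero constant.
\end{proof}

\subsection{An estimate valid for all divisors.}

\begin{prop}\label{deep}
$(i)$ We have $b(E)\geq0$ and $a(E)\geq-(m+o(1))\,b(E)$.

$(ii)$ There is a model $f=F(t^{u_0}x_0,\dots,t^{u_m}x_m)$, with $F\in V\otimes k((t))$ and $u\in\mathbb Q^n$, which has two properties: $Nh\leq Cd\,b(E)$, and the point $\frac dn(1,\dots,1)$ lies in the convex hull of the exponents of $f_0$.
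\end{prop}

\begin{proof}
Put $h'=h-s$. Let $w$ be a vertical valuation and $\kappa>0$ a rational number. After a base change we may assume that $\kappa w(J)-\lambda(w)$ lies in the value group of $w$. Then every local section of $\mathcal J(J^\kappa)$ has order at least $\kappa w(J)-\lambda(w)$ along $w$. It has at least this order on every section through a general point of the component defining $w$. The reductions of these sections are general points of the centre of $w$.

Suppose that, for some model, $\PP^m_k$ is spanned by the centres of extremal valuations having a common value $\lambda(w)=\lambda$. For them, Claim \ref{teis} gives $w(J)\geq s+(d/n-1)\lambda$. So Lemma \ref{vertex} with $r=m$ gives
$$h\geq s+\Bigl(\frac dn-1-\frac{d-1}{n+1}\Bigr)\lambda\geq s+\frac{d\lambda}{2n(n+1)}.$$
Since $s\leq d\lambda$, for such a model we have
\begin{equation}\label{coer}
h'\geq0,\qquad \lambda\leq Ch'/d,\qquad h\leq Ch'.
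\end{equation}

Fix an extremal valuation $w$. It defines a norm on the linear forms over $\KK$. Choose an orthonormal basis of this norm as coordinates. In the resulting model the centre $W$ of $w$ lies in no hyperplane, so (\ref{coer}) holds.

Since $W$ is irreducible and non-degenerate, a general hyperplane is spanned by $m$ general points of $W$. Thus $m$ general sections as above span a hyperplane $\Pi$ with general reduction. By the restriction theorem, Lemma \ref{vertex} applies to $J|_\Pi$ with $r=m-1$. It gives
$$h_1:=\bar e(J|_\Pi,d-1)\geq w(J)-\frac{d-1}{n}\lambda\geq s-\lambda=h-h'-\lambda.$$
(The first inequality is trivial if its right side is not positive.) By Claim \ref{teis}, Lemma \ref{chow}, (\ref{binom}) and (\ref{coer}),
$$\frac AN\geq\Bigl(1-\frac1d\Bigr)^m\Bigl(h+\frac{mh_1}{d-1}\Bigr)\geq h-\Bigl(\frac md+O(d^{-2})\Bigr)h'.$$
This proves $(i)$.

For $(ii)$, start with a form $F$ over $k((t))$. Choose a basis $x_i$ of the linear forms over $k((t))$ which is orthogonal for $w$. Put $u_i=w(x_i/x_0)$ and pass to the coordinates $x_i'=t^{-u_i}x_i$. The Galois conjugates of $w$ are extremal, and in these coordinates they have the same $\lambda$.

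We check that their centres span $\PP^m_k$. Let $\ell\neq0$ be a $k$-linear combination of the $x_i'$, and group its terms by the class of $u_i$ modulo $\ZZ$. Each non-zero group has value $0$ and is a $k$-linear combination of conjugates of $\ell$. So some conjugate of $w$ takes the value $0$ on $\ell$.

Hence (\ref{coer}) holds for the model $F(t^ux)$, where a constant is added to all $u_i$ to make the form integral with non-zero reduction. Finally, write $F=\sum c_\alpha x^\alpha$ and minimize $\sum u_i$ subject to $v(c_\alpha)+\langle u,\alpha\rangle\geq0$. This linear program is bounded because $h\geq0$, and it has a rational solution. Passing to this solution does not increase $h$. The condition on the convex hull is the duality theorem of linear programming.
\end{proof}

\subsection{On models with fractional exponents.}

\begin{prop}\label{age}
If the model in Proposition {\rm\ref{deep}$(ii)$} is not defined over $R$, then $A\geq cd^m-n^2$.
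\end{prop}

\begin{proof}
The coefficient of $x^\alpha$ in each $\xi_lf$ lies in $\OO\cap t^{\langle u,\alpha\rangle}k((t))$. So its valuation is at least the fractional part $\{\langle u,\alpha\rangle\}$. Expanding the determinant which defines $A$, we get
$$A\geq\sum_{|\alpha|=d}\{\langle u,\alpha\rangle\}-n^2.$$

Note that $\langle u,\alpha\rangle\in\ZZ$ for the exponents of $f_0$. Choose $z_i\equiv u_i-u_0\pmod\ZZ$ with $|z_i|\leq1/2$, and put $\zeta=\max|z_i|$. Then $\zeta>0$, since otherwise $f$ is defined over $R$.

Suppose $d\zeta\leq1/4$. Then $\langle z,\alpha\rangle$ varies by at most $1/2$. So it is constant on the exponents of $f_0$, and equals its value at $\alpha^*=\frac dn(1,\dots,1)$. Hence for all $\alpha$
$$\langle u,\alpha\rangle\equiv\langle z,\alpha-\alpha^*\rangle\in[-1/2,1/2].$$
The last expression sums to zero over the cyclic shifts of $\alpha$, and it vanishes for only $O(d^{m-1})$ exponents. So it is negative for at least $N/n-O(d^{m-1})$ exponents. Each of them contributes at least $1/2$.

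Suppose $d\zeta>1/4$, and let $\zeta=|z_i|$. There is a positive integer $q\leq d/2$ such that $qz_i$ is at distance at least $1/16$ from $\ZZ$. If $x_0^q$ divides $x^\alpha$, then one of the monomials $x^\alpha$ and $x^\alpha(x_i/x_0)^q$ contributes at least $1/16$. There are at least $cd^m$ such $\alpha$, and each monomial is counted at most twice.
\end{proof}

\subsection{On models with integral exponents.}
For a model over $R$ the numbers $A$ and $e$ are integers. Also $A\geq1$, since $t$ divides $\xi_1f$. The next statement refines Lech's inequality $e\leq n!A$.

\begin{prop}\label{integral}
Let $f$ be a model over $R$.

$(i)$ We have $A-e/n!\geq\frac12A^{1/n}$.

$(ii)$ If $A\leq d$, then $e\leq2^{A-1}$.

$(iii)$ If $\max(4,m+1)\leq A\leq d$, then $A-e/n!\geq m+\frac12$.
\end{prop}

\begin{proof}
Consider the lattices of colength $A$ in $V\otimes R$ on which all resultants are divisible by $t^e$. They form a projective scheme with an action of $GL_n(k)$. It contains $\Lambda$, by Claims \ref{mult}$(ii)$, \ref{teis} and (\ref{binom}). So it has a point $\bigoplus Rt^{\rho(\alpha)}x^\alpha$ fixed by a Borel subgroup.

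Use affine exponents $\alpha\in\ZZ^m_{\geq0}$, $|\alpha|\leq d$, and let $\epsilon_1,\dots,\epsilon_m$ be the standard basis. Then $\sum\rho(\alpha)=A$ and
$$\rho(\alpha)\geq\rho(\alpha+\epsilon_1)\geq\dots\geq\rho(\alpha+\epsilon_m).$$
By Claim \ref{mult}, we have $e\leq n!\int\bar\rho$.

Let $A'$ be the sum of $\rho(\alpha)$ over the $\alpha$ having a zero coordinate. The simplex of exponents is a dilated alcove of the affine Weyl group of type $A_m$; triangulate it by alcoves. An interior lattice point is a vertex of $n!$ alcoves, and a boundary point of at most $n!/2$. Bounding $\bar\rho$ by the piecewise linear interpolation of $\rho$, we obtain
\begin{equation}\label{trap}
A-e/n!\geq A'/2.
\end{equation}

Put $p_0=\rho(0)$. For $i\geq1$, let $p_i$ be the number of points of the $i$-th axis at which $\rho>0$. Then $A\leq p_0\cdots p_m$ and every $p_i\leq A'$, which gives $(i)$.

If $A\leq d$, then $\rho(p_i\epsilon_i)=0$ for $i\geq1$. Hence $\bar\rho\leq p_0\max(0,1-\sum\alpha_i/p_i)$, and
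\begin{equation}\label{prod}
e\leq p_0\cdots p_m,\qquad\sum_{i=0}^m(p_i-1)\leq A-1.
\end{equation}
This gives $(ii)$.

For $(iii)$, first let $A\geq2m+2$. By (\ref{trap}), it is enough to show $A'\geq2m+1$, and we may assume $A'<A$. Then $\rho$ is positive at $(1,\dots,1)$. So it is positive at all vectors with coordinates $0,1$ and at $2\epsilon_1$, and $A'\geq2^m$. This suffices for $m\geq3$. If $m=2$ and $A'=4$, then $\rho\leq1$ and $\rho(2\epsilon_2)=\rho(3\epsilon_1)=0$. This forces $A=5$, a contradiction.

Now let $A\leq2m+1$. For $m\geq3$, the concave function $A-2^{A-1}/n!$ exceeds $m+\frac12$ at $A=m+1$ and at $A=2m+1$, so $(ii)$ suffices. For $m=2$, (\ref{prod}) gives $e\leq8$ if $A=4$, and $e\leq12$ if $A=5$.
\end{proof}

\begin{claim}\label{codim}
Let $f$ be a model over $R$. Let $W\subset V$ be the smallest closed $GL_n$-invariant complex subvariety with $f_0\in W(k)$. Then $A\geq\operatorname{codim}W$.
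\end{claim}

\begin{proof}
By minimality, $f_0$ is a smooth point of $W$. The reductions of the generators of $\Lambda$ are tangent to $W$ at $f_0$.
\end{proof}

The hypothesis of Theorem \ref{main} is used only in the following claim.

\begin{claim}\label{ram}
Suppose that $\varphi$ is ramified along every component of $\varphi^{-1}(\mathcal B)$. If $f$ is a model over $R$ with $e>0$, then $A\geq2$.
\end{claim}

\begin{proof}
Assume $A=1$. Then $e=1$ by Proposition \ref{integral}$(ii)$, and $W=\{\Delta=0\}$ by Claim \ref{codim}. The generic translate $f\circ g$, together with $\CC(Y)\subset k((t))$, embeds $\CC(X)$ in $k((t))(GL_n)$. The $t$-adic valuation of the latter field is integer-valued and has centre $\mathcal B$ on $\PP(V)$. On $X$ it is therefore a positive integer multiple of the order along a component of $\varphi^{-1}(\mathcal B)$. It takes the value $1$ on a local equation of $\mathcal B$, so $\varphi$ is unramified along that component.
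\end{proof}

\section{The Yukawa coupling of cyclic coverings}

\subsection{Two Hodge bundles.}\label{hodge}
For a non-singular form $f$, let $Z_f\subset\PP^n$ be the hypersurface $z^d=f(x)$. The forms
$$\omega=\frac{\Omega}{z^n}\qquad\text{and}\qquad\omega_P=\frac{P\,\Omega}{z^{d-n}},\quad\deg P=d-2n,$$
span two eigenspaces of the covering group in $H^{m,0}(Z_f)$, with opposite characters. Let $\res_f$ be the Grothendieck residue with respect to $\partial_0f,\dots,\partial_mf$. It is a linear function on the forms of degree $n(d-2)=md+(d-2n)$. If $f$ varies in a family and $\eta_1,\dots,\eta_m$ are vector fields on the base, the formula of Carlson and Griffiths \cite{CG} gives
\begin{equation}\label{yuk}
\langle\nabla_{\eta_1}\cdots\nabla_{\eta_m}\omega,\ \omega_P\rangle=\mathrm{const}\cdot\res_f(\eta_1f\cdots\eta_mf\cdot P).
\end{equation}
The constant is non-zero and does not depend on $f$. This multilinear form is the {\it Yukawa coupling}.

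Choose a finite Galois extension $K$ of $\CC(Y)$ over which the generic hypersurface is given by a form $f^\circ$ with $\Delta(f^\circ)=1$. Enlarge $K$ so that the monodromy of $H^m(Z_{f^\circ},\ZZ/3)$ is trivial; then all local monodromies are unipotent. Let $\pi:Y'\to Y$ be a smooth projective model of $K$ on which the family is smooth outside a normal crossing divisor.

The two eigenspaces extend to direct summands $\mathcal L$ and $\mathcal E$ of the top Hodge bundle of Deligne's canonical extension. Three standard facts will be used.

\begin{itemize}
\item[(H1)] The bundle $\mathcal E$ is nef \cite{Ka}.
\item[(H2)] The Yukawa coupling of logarithmic vector fields with sections of $\mathcal L$ and $\mathcal E$ is regular \cite{Sch}.
\item[(H3)] At the generic point of a divisor, the top Hodge bundle consists of the relative $m$-forms which become regular on a semistable model \cite{St}.
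\end{itemize}

Let $f$ be a model at $E$, and fix an embedding $K\subset\KK$ over $\CC(Y)$. After a base change, the map $Z_f\to\PP^m$ is \'etale along any given vertical valuation. So (H3) describes the lattices of $\mathcal L$ and $\mathcal E$:
\begin{equation}\label{lat}
\mathcal L_E=t^{ns/d}\,\OO\,\omega\subset\OO\,\omega,\qquad
\mathcal E_E\subset\{\omega_P:\ P\in\OO[x]\}.
\end{equation}

\subsection{Admissible lattices.}
Let $T^{\log}_E\subset T_E$ be the $\OO$-lattices in $T_Y\otimes\KK$ given by $T_Y(-\log E)$ and $T_Y$. Call a lattice $T'_E$ {\it admissible} if the Yukawa coupling takes values in $\OO$ on $(T'_E)^m\times\mathcal L_E\times\mathcal E_E$. Define $\nu$ and $\beta$ by
$$\det T^{\log}_E=t^{\nu}\det T'_E,\qquad\beta=\operatorname{length}\bigl((T_E+T'_E)/T'_E\bigr).$$
By (H2), the lattice $T^{\log}_E$ is always admissible; it has $\nu=0$ and $\beta=1$. Call $E$ {\it good} if it has a model over $R$ with $e=0$, and {\it bad} otherwise.

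\begin{prop}\label{adm}
$(i)$ If $E$ is good, then $a(E)\geq1$ and there is an admissible lattice with $\nu\geq1$ and $\beta=0$. All but finitely many $E$ are good and have $T_E$ as this lattice.

$(ii)$ If $E$ has a model over $R$ with $2\leq A\leq\max(3,m)$, then there is an admissible lattice with $\nu\geq1$ and $\beta\leq2$.
\end{prop}

\begin{proof}
In both cases the forms $x_i\partial_jf_0$ are linearly independent. In $(i)$ this holds because $f_0$ is non-singular. In $(ii)$ it follows from Claim \ref{codim}. Indeed, a non-zero element of $\mathfrak{gl}_n$ has rank at least $d$ on $V$, so the forms annihilated by some such element have codimension at least $d-n^2$.

The map $\eta\mapsto\eta f$ identifies $T_Y\otimes\KK$ with the quotient of $V\otimes\KK$ by the span of the $x_i\partial_jf$. Let $M\subset V\otimes\OO$ be a lattice containing these forms, and let $T'_E$ be its image. Then
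$$\nu=A-\operatorname{colength}M,\qquad\beta\leq\operatorname{colength}M.$$
In case $(i)$ take $M=V\otimes\OO$. The residue is integral because $\Delta(f)$ is a unit, and $a(E)=\nu=A$. For almost all $E$, the form $f^\circ$ is a model over $R$ with $e=0$ and $A=1$.

In case $(ii)$, $f_0$ has isolated singularities. Indeed, the reduction of $\Lambda$ vanishes on the singular locus by Claim \ref{teis}, and a curve imposes more than $d$ conditions on $V$. So $J$ defines a finite local complete intersection $\Sigma\subset\PP^m_R$ of length $e$.

Twist the Koszul resolution of $\mathcal O_\Sigma$ by $n(d-2)$. Its only term with higher cohomology is the last one, $\mathcal O(-n)$. Hence the forms of degree $n(d-2)$ vanishing on $\Sigma$, modulo the homogeneous Jacobian ideal, make up a free module of rank one. Its generator is $\det(f_{ij})$, where $\partial_if=\sum f_{ij}x_j$, and this form has residue $1$. By (\ref{yuk}) and (\ref{lat}), the lattice $T'_E$ is therefore admissible whenever all products of $m$ elements of $M$ vanish on $\Sigma$.

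Let $A\in\{2,3\}$. Then $e\leq2A-2$ by Proposition \ref{integral}$(ii)$. After adjoining $t^{1/2}$, the local rings of $\Sigma$ are Gorenstein Artin algebras of even length. In such an algebra, let $I$ be maximal among the ideals of square zero. The duality form on $I^\perp/I$ has no non-zero isotropic submodule. So the socle of $I^\perp/I$ is anisotropic; it has length at most one and splits off. Thus $I^\perp/I$ has length at most one, and $I=I^\perp$ by parity. Let $M$ consist of the forms which restrict into $I$ at each point of $\Sigma$. Its colength is at most $e/2\leq A-1\leq2$, as required.

Let $4\leq A\leq m$, and put $j=A-1$. Suppose the Hessian of $f_0$ in affine coordinates has corank $q$ at a singular point. Claim \ref{codim} gives $A\geq1+q(q+1)/2$, so $q+1\leq j$. Modulo $m-q$ elements of $J$, the local ring of $\PP^m_R$ at this point is regular of dimension $q+1$. The Brian\c con--Skoda theorem \cite{LS} gives $(\overline J)^{\,q+1}\subset J$ there. So products of $j$ elements of $\Lambda$ vanish on $\Sigma$.

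Choose a basis $g_i$ of $V\otimes R$ such that the $t^{r_i}g_i$ form a basis of $\Lambda$. Let $M$ be spanned by the $t^{jr_i/m}g_i$. For any $m$ numbers, $j/m$ times their sum is at least the sum of the $j$ smallest. So products of $m$ elements of $M$ vanish on $\Sigma$. Finally, $\nu=A(m-A+1)/m\geq1$, and $\beta\leq1$ because $M\supset\Lambda$.
\end{proof}

\subsection{A global inequality.}

\begin{prop}\label{global}
Let $\gamma$ be a movable class on $Y$ with $\mu_{\min}(T_Y)\geq0$, and put $\gamma_E=E\cdot\gamma\geq0$. For each prime divisor $E$ choose an admissible lattice $T'_E$, equal to $T_E$ for almost all $E$. Then
\begin{equation}\label{g1}
\sum_E\gamma_E\,(a(E)-1)\leq0,
\end{equation}
\begin{equation}\label{g2}
\sum_E\gamma_E\Bigl(\nu(E)-1+\frac{nD}{mN}\,b(E)\Bigr)\leq o(1)\sum_E\gamma_E\,\beta(E).
\end{equation}
\end{prop}

\begin{proof}
Enlarge $K$ so that all the lattices have bases defined over $K$. They determine a reflexive modification $T'$ of $\pi^*T_Y$. We compute degrees on $Y'$ with respect to $\pi^*\gamma/\deg\pi$. The $\pi$-exceptional divisors then have degree zero and can be ignored.

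The determinant of the $N$ forms $\eta_1f^\circ,\dots,\eta_Df^\circ$ and $x_i\partial_jf^\circ$ is a rational section of $\pi^*K_Y$. If $f=f^\circ\circ g$ is a model at $E$, then $h=\frac dnv(\det g)$. By the transformation rule in \S\ref{models}, this section has order $a(E)-1$ at every place over $E$. So the left side of (\ref{g1}) equals $K_Y\cdot\gamma\leq0$.

In the same way, (\ref{lat}) shows that the form $\omega$ attached to $f^\circ$ has order $\frac nd(h-s)$ in $\mathcal L_E$. Thus
\begin{equation}\label{degs}
\deg\mathcal L=\frac nN\sum\gamma_Eb(E)\geq0,\qquad\deg T'\geq\sum\gamma_E(\nu(E)-1).
\end{equation}

Put $B=\sum\gamma_E\beta(E)$. Every quotient of $\pi^*T_Y$ has non-negative degree, so every torsion-free quotient of $T'$ has degree at least $-B$. Hence the negative Harder--Narasimhan slopes of $T'$, counted with multiplicity, have sum at least $-B$.

Let $\mathcal F_\mu\subset T'$ be the step of the filtration with slopes $\geq\mu$. Suppose that $\mu_1+\dots+\mu_m+\deg\mathcal L>0$. By (H1), the sheaf $\mathcal F_{\mu_1}\otimes\dots\otimes\mathcal F_{\mu_m}\otimes\mathcal L\otimes\mathcal E$ has positive minimal slope, so the Yukawa coupling vanishes on it. By (\ref{yuk}), we obtain a flag in the degree $d$ part of the Jacobian ring of $f^\circ$ for which the corresponding residues vanish.

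The existence of a flag of this type with these vanishings is a closed $GL_n$-invariant condition on non-singular forms. It holds for $f^\circ$, hence for all such forms, and in particular for $\sum x_i^d$. The Jacobian ring of this form is $\CC[x]/(x_0^{d-1},\dots,x_m^{d-1})$. Its degree $d$ part has the monomial basis indexed by
$$\mathcal M=\{\alpha\in\ZZ^n:\ |\alpha|=d,\ 0\leq\alpha_i\leq d-2\}.$$
The diagonal torus acts on this ring, and the residue is semi-invariant. By Borel's fixed point theorem we may take the flag to be monomial.

Thus the $D$ slopes of $T'$ can be labelled by $\mathcal M$. Let $\rho(\alpha)$ be the slope labelled by $\alpha$, increased by $\frac1m\deg\mathcal L$. Write $\mathbf 1=(1,\dots,1)$ and $\rho_-=\max(0,-\rho)$. Then $\sum\rho_-\leq B$, and
\begin{equation}\label{tuple}
\rho(\alpha^1)+\dots+\rho(\alpha^m)\leq0\quad\text{whenever}\quad\alpha^1+\dots+\alpha^m\leq(d-2)\mathbf 1.
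\end{equation}
We have $\sum\rho=\deg T'+\frac Dm\deg\mathcal L$. So by (\ref{degs}) it remains to prove that $\sum\rho\leq o(1)B$.

Call $\alpha$ interior if all its coordinates are at least $2$. The $m$ non-trivial cyclic shifts of an interior $\alpha$ have sum $d\mathbf 1-\alpha\leq(d-2)\mathbf 1$. Summing (\ref{tuple}) over these tuples, we see that the sum of $\rho$ over the interior exponents is at most $0$.

For any other $\alpha$, let $P(\alpha)$ be the set of $\alpha'\in\mathcal M$ with $\alpha+(m-1)\alpha'\leq(d-2)\mathbf 1$. Let $d-q$ be the largest coordinate of $\alpha$, say $\alpha_0$, so that $2\leq q\leq d-d/n$. We claim that $|P(\alpha)|\geq cqd^{m-1}$.

Indeed, there are at least $(q-1)/(m-1)$ choices for $\alpha'_0$. The other $m$ coordinates range over a box with sides $(d-2-\alpha_i)/(m-1)\geq(d/2-2)/(m-1)$. These sides have total length at least $d+(d/n-2m)/(m-1)$, while the prescribed sum $d-\alpha_0'$ lies between $d/n$ and $d$. Such a slice of the box has at least $cd^{m-1}$ lattice points, which proves the claim.

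Averaging (\ref{tuple}) over $P(\alpha)$ gives $\rho(\alpha)\leq(m-1)B/|P(\alpha)|$. There are $O(q^{m-2})$ non-interior exponents with a given $q$. Therefore
$$\sum\rho\leq CB\,d^{1-m}\sum_{q=2}^dq^{m-3}=O\Bigl(\frac{\log d}{d}\Bigr)B.\qedhere$$
\end{proof}

\section{Calculation of the Kodaira dimension}

\subsection{Proof of Theorem \ref{main}.}
Put $\theta=(m-\frac35)^{-1}$. For $m\geq2$ we have
\begin{equation}\label{theta}
\theta m<\frac nm,\qquad\theta\Bigl(m-\frac12\Bigr)=1+\frac\theta{10}.
\end{equation}
For a divisor $E$ with an admissible lattice, set
$$\Phi(E)=\theta\,(a(E)-1)+\nu(E)-1+\frac{nD}{mN}\,b(E).$$

\begin{claim}\label{local}
Under the hypothesis of Theorem {\rm\ref{main}}, and for $d$ large, every bad divisor has an admissible lattice with $\Phi\geq\theta/20$ and $\beta\leq2$.
\end{claim}

\begin{proof}
We use $T_E^{\log}$ in all cases but the last. By Proposition \ref{deep}$(i)$,
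$$\Phi\geq\Bigl(\frac nm-\theta m-o(1)\Bigr)b-\theta-1.$$
By (\ref{theta}), there is $b_0=b_0(m)$ such that $\Phi\geq1$ if $b\geq b_0$.

Let $b<b_0$. We take the model of Proposition \ref{deep}$(ii)$, for which $Nh=O(d)$, and use the bound $\Phi\geq\theta(a-1)+\nu-1$. If this model is not defined over $R$, then $a\geq cd^m-O(d)$ by Proposition \ref{age}. Since $m\geq2$, we get $\Phi\geq1$.

So assume that the model is defined over $R$. Then $e>0$ because $E$ is bad, and $A\geq2$ by Claim \ref{ram}. Since $Nh=(1+O(1/d))\,e/n!$, we have $e=O(d)$ and
$$a=A-\frac e{n!}+O\Bigl(\frac ed\Bigr).$$
By Proposition \ref{integral}$(i)$, there is $A_0=A_0(m)$ such that $\Phi\geq1$ if $A\geq A_0$.

Let $A<A_0$. Then $e\leq n!A_0$, so $a=A-e/n!+o(1)$. If $A\geq\max(4,m+1)$, then Proposition \ref{integral}$(iii)$ and (\ref{theta}) give $\Phi\geq\theta/10-o(1)$.

Finally, let $2\leq A\leq\max(3,m)$, and take the lattice of Proposition \ref{adm}$(ii)$. Then $\nu\geq1$, and Proposition \ref{integral}$(ii)$ gives
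$$\Phi\geq\theta\Bigl(A-1-\frac{2^{A-1}}{n!}\Bigr)-o(1)\geq\frac23\theta-o(1).\qedhere$$
\end{proof}

Choose $Y$ so that it has a morphism to the geometric invariant theory quotient of $\PP(V)$ by $SL_n$. This morphism is generically finite, so the pull-back of the ample divisor $\Delta=0$ is big. All components of this pull-back are bad, since the generic point of a good divisor maps to the class of a non-singular form.

Suppose that $Y$ is not of general type, and take $\gamma$ from Lemma \ref{gamma}. A big divisor has positive degree on $\gamma$. Hence the sum $S$ of the $\gamma_E$ over the finitely many bad divisors is positive.

For the bad divisors choose the lattices of Claim \ref{local}. For the good ones choose those of Proposition \ref{adm}$(i)$; they have $\Phi\geq0$ and $\beta=0$. Adding $\theta$ times (\ref{g1}) to (\ref{g2}), we obtain
$$\frac\theta{20}S\leq\sum_E\gamma_E\Phi(E)\leq o(1)\,S.$$
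This is impossible for large $d$. All the thresholds used depend only on $m$, so the theorem is proved. \qed

\subsection{Proofs of the corollaries.}
A connected finite \'etale covering of the moduli stack is the same as an equivariant \'etale covering of $\PP(V)\setminus\mathcal B$. Extend it over $\PP(V)$ by normalization. If its degree exceeds one, then it is ramified along some divisor over $\mathcal B$, by purity and because $\PP(V)$ is simply connected. If it is Galois, then it is ramified along all such divisors, and Theorem \ref{main} applies.

A vanishing cycle has intersection number $\pm1$ with another vanishing cycle, as one sees from a singularity of type $A_2$. So the Picard--Lefschetz transformation is non-trivial modulo every $\ell\geq2$. This proves Corollary \ref{c1}.

A loop around a general nodal plane curve acts on the inflection points as a product of two disjoint $3$-cycles (\cite{Ku1}; for cubics see also \cite{Ku2}). It moves six points, so it fixes no numbering which omits at most five of them.

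The same loop acts non-trivially on the bitangents. Indeed, consider a line through the node which is tangent to the curve at another point. In the smoothing $xy=t$ it splits into two bitangents, distinguished by the sign of $\sqrt t$. Thus Theorem \ref{main} applies to both coverings, which proves Corollary \ref{c2}.

In the setting of Corollary \ref{c3}, let $H\subset G$ be a subgroup containing no conjugate of $\tau$. Then $\tau$ has no fixed points on $G/H$. So $X/H\to\PP(V)$ is ramified along every divisor over $\mathcal B$, and $(X/H)/PGL_n$ is of general type. No curve of geometric genus $\leq1$ passes through a very general point of it. If the monodromy group over $B$ were $H$, then $B$ would lift birationally to $X/H$ and map onto such a curve. Since $G$ has finitely many subgroups, Corollary \ref{c3} follows. \qed

\end{document}
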